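\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Exm}[Thm]{Example}
\numberwithin{equation}{section}

\newcommand{\sm}{\left(\smallmatrix}
\newcommand{\esm}{\endsmallmatrix\right)}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A_f}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\fT}{\mathfrak T}

\begin{document}
\title{Points of small degree on intermediate modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for large $N$ a non-cuspidal, non-CM point of bounded degree on $X_0(N)$ is inert in $X_1(N)$ and has degree at least $2^{\omega(N)}$. So on every curve $X_\Delta(N)$ between the two, the degree of such a point is at least the degree of the map to the Atkin--Lehner quotient $X_0^*(N)$. It follows that the non-hyperelliptic intermediate curves of genus $>1$, taken all together, have only finitely many quadratic points besides cusps and CM points.
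\end{abstract}

\maketitle \setcounter{section}{-1}

\section{Introduction}
Let $\Delta$ be a subgroup of $(\Z/N\Z)^*$ containing $-1$, and let $i(\Delta)$ be its index. The modular curve $X_\Delta(N)$ over $\Q$ classifies elliptic curves together with the $\Delta$-orbit of a point of order $N$. There are Galois coverings
$$X_1(N)\to X_\Delta(N)\to X_0(N)\to X_0^*(N),$$
where $X_0^*(N)$ is the quotient by all Atkin--Lehner involutions $W_r$. The second map has degree $i(\Delta)$. The third has degree $2^{\omega(N)}$, where $\omega(N)$ is the number of primes dividing $N$. The curve $X_\Delta(N)$ is {\it intermediate} if $\{\pm1\}\subsetneq\Delta\subsetneq(\Z/N\Z)^*$. The degree of a point $x$ is $\deg x=[\Q(x):\Q]$, and $x$ is {\it non-special} if it is neither a cusp nor a CM point.

Bars \cite{Ba} found the curves $X_0(N)$ with infinitely many quadratic points. For the intermediate curves, Jeon, Kim and Schweizer deduced the answer from their classification of the bielliptic ones.

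\begin{Prop}\cite[Theorem 0.3]{JKS}\label{jks}
An intermediate curve of genus $>1$ has finitely many points of degree $\le2$, unless it is the hyperelliptic curve with $N=21$ and $\Delta=\{\pm1,\pm8\}$.
\end{Prop}

This concerns one curve at a time. One wants to know which points remain as $N$ and $\Delta$ vary. For $X_1(N)$ this is settled by Kamienny \cite{Kam} and Merel \cite{Me} (see also \cite{Y}): for large $N$ only cusps have degree $\le d$. Their method forces a point into the cusps modulo a small prime, and this step fails if $\Delta$ is large.

For $X_0(N)$ there are the theorem of Mazur \cite{Ma} over $\Q$ and results of Momose \cite{Mo} over a fixed field. Balakrishnan and Mazur \cite{BM} conjecture that $X_0(N)$ has no non-special quadratic points for large $N$. The work closest to ours is that of Parent \cite{Par}. Assuming a conjecture of Brumer, he bounds by $O(p^5\log p)$ the height of those quadratic points of $X_0(p)$ which do not lie over $X_0^*(p)(\Q)$.

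We prove the following two unconditional theorems.

\begin{Thm}\label{main}
For every $d$ there is a constant $C(d)$ with the following property. Let $N>C(d)$, and let $x_0$ be a non-special point of $X_0(N)$ with $\deg x_0\le d$. Then:
\begin{itemize}
\item[(a)] The points of $X_1(N)$ above $x_0$ are all conjugate over $\Q(x_0)$. So for every $\Delta$, the points of $X_\Delta(N)$ above $x_0$ have degree $i(\Delta)\deg x_0$.
\item[(b)] $\deg x_0\ge2^{\omega(N)}$.
\end{itemize}
In particular, if $N>C(d)$ and $X_\Delta(N)$ has a non-special point of degree $d$, then
\begin{equation}\label{bound}
d\ \ge\ 2^{\omega(N)}\,i(\Delta)=\deg\big(X_\Delta(N)\to X_0^*(N)\big).
\end{equation}
\end{Thm}

\begin{Thm}\label{quad}
\begin{itemize}
\item[(a)] The intermediate curves of genus $>1$ other than the hyperelliptic one have, in total, only finitely many non-special points of degree $\le 2$.
\item[(b)] If $N$ is large and $X_0(N)$ has a non-special point of degree $\le2$, then $N$ is prime and the point lies over $X_0^*(N)(\Q)$. So the conjecture of Balakrishnan and Mazur holds for composite levels.
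\item[(c)] Let $p$ be a large prime and $\Delta\ne\F_p^*$. The non-cuspidal points of degree $\le2$ on $X_\Delta(p)$ are exactly the following.
\begin{center}
\begin{tabular}{c|c|c}
$i(\Delta)$ & $p$ & points\\ \hline
$2$ & $5 \bmod 8$ & two, with $j=1728$, over $\Q(\sqrt{-1})$\\
$3$ & $4,7\bmod 9$ & two, with $j=0$, over $\Q(\sqrt{-3})$
\end{tabular}
\end{center}
\end{itemize}
\end{Thm}

In terms of moduli, $x_0$ is represented by an elliptic curve $E$ over $K=\Q(x_0)$ with a cyclic subgroup $\cC$ of order $N$. The Galois group $G_K$ acts on $\cC$ by the {\it isogeny character} $\lambda$. Theorem \ref{main}(a) says that $\lambda$ maps $G_K$ onto $(\Z/N\Z)^*/\{\pm1\}$.

\begin{Exm}
By \cite[Example 0.6]{JKS}, for all but finitely many $61$-isogenies over quadratic fields the $x$-coordinate of a generator of the kernel has degree $30$ over that field. Theorem \ref{main}(a) is the uniform version. For large $N$, and without exception among the non-special points of degree $\le d$, that coordinate has degree $\varphi(N)/2$ over $K$.
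\end{Exm}

\begin{Exm}
An intermediate curve of large level has no non-special points of degree $1$, $2$, $3$ or $5$. It has one of degree $4$ if and only if $N$ is prime, $i(\Delta)=2$, and $X_0^*(N)$ has a non-special rational point.
\end{Exm}

Every non-special rational point of $X_0^*(N)$ lifts to a point of degree at most $2^{\omega(N)}i(\Delta)$ on $X_\Delta(N)$. So making \eqref{bound} strict would prove the conjecture of Elkies \cite{El} that no such points exist for large $N$ (see \cite{AHS}). We do not prove that conjecture, and therefore we do not settle the quadratic points of $X_0(p)$. Nor have we computed $C(d)$.

The proof combines several known tools: Mumford's inequality \cite{Mu}, generating series of Hecke correspondences as in \cite{GZ}, and Kato's theorem \cite{Kat}. As in \cite{BP}, a lower bound for the height comes from isogeny estimates. From these we derive a maximum principle. It turns an approximate functional equation into an approximate identity between divisors, which can then be read coefficient by coefficient.

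Section \ref{heights} estimates the N\'eron--Tate pairing. Section \ref{hecke} constructs divisors whose class is zero, and Section \ref{mass} proves the maximum principle. Parts (b) and (a) of Theorem \ref{main} are proved in Sections \ref{AL} and \ref{char}, and Theorem \ref{quad} in Section \ref{quadratic}.

\section{Heights}\label{heights}

Let $X=X_\Delta(N)$ with $N\ge2$, let $J$ be its Jacobian, and let $\mu\ge N$ be the degree of $j:X\to\mathbb P^1$. We write $h(x)$ for the absolute logarithmic height of $j(x)$.

The {\it class} of a point $x$ is the class of $x-\mu^{-1}j^*(\infty)$ in $J(\overline\Q)\otimes\R$. We extend this linearly to divisors of any degree. Fibres of $j$ have class zero, and so do cusps, by the Manin--Drinfeld theorem. Hence classes are compatible with maps between modular curves and with Hecke correspondences. The N\'eron--Tate pairing of classes is denoted by $\langle\ ,\ \rangle$ and its norm by $\|\ \|$.

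Let $v$ run over the places of a sufficiently large number field $K$, and put $n_v=[K_v:\Q_v]/[K:\Q]$. We regard $X$ as a Riemann surface or as a Berkovich curve over $\C_v$. On $\mathbb P^1$ take the uniform probability measure on the unit circle, respectively the point mass at the Gauss point. Let $\nu_v$ be its pull-back under $j$, divided by $\mu$.

Let $g_v(x,y)$ be the Green function of $\nu_v$ (see \cite{Th} for finite $v$). It is symmetric and has a singularity $-\log|x-y|_v$. As a function of $y$ it has Laplacian $\nu_v-\delta_x$ and mean zero with respect to $\nu_v$. By uniqueness, summing $g_v(x,\cdot)$ over a fibre of a covering of curves over the $j$-line gives the Green function of the lower curve. In particular
\begin{equation}\label{trace}
\sum_{y\in j^*(b)}g_v(x,y)=l_v(j(x),b),\qquad
l_v(a,b)=\log\frac{\max(1,|a|_v)\max(1,|b|_v)}{|a-b|_v}.
\end{equation}

For disjoint divisors $A,B$ of degree zero, the Faltings--Hriljac formula \cite{Hr} reads $\langle A,B\rangle=-\sum_vn_vg_v(A,B)$. Apply it to $x-\mu^{-1}j^*(a)$ and $y-\mu^{-1}j^*(b)$ for general $a,b$. With \eqref{trace} we get
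\begin{equation}\label{pairing}
\langle x,y\rangle=\frac{h(x)+h(y)}\mu-\sum_vn_vg_v(x,y)\qquad(x\ne y).
\end{equation}

In this section $c_v$ denotes non-negative numbers, not always the same, such that $\sum_vn_vc_v\ll\log N$ with an absolute constant.

\begin{Lem}\label{mumford}
We have $g_v\ge-c_v/\mu$. Hence for $x\neq y$
$$\langle x,y\rangle\le\big(h(x)+h(y)+O(\log N)\big)/\mu .$$
\end{Lem}

\begin{proof}
By summing over fibres, it suffices to bound $g_v$ on $X(12N)$. In this proof $\mu$ refers to that curve. By symmetry and the minimum principle, we may assume that both arguments lie in the support of $\nu_v$. If $v$ is finite and prime to $12N$, the support is one point and the value is $0$.

Let $v\mid\ell$, where $12N=\ell^kN'$ with $k\ge1$ and $\ell\nmid N'$. The Katz--Mazur model over $\Z[\zeta_{12N}]$ is regular. Its fibre at $v$ consists of $r=\ell^{k-1}(\ell+1)$ Igusa curves $I_i$, which are permuted transitively. Each of them passes through all $s=(\ell-1)\mu'/12$ supersingular points, where $\mu'$ is the degree of $X(N')$ over the $j$-line \cite[Theorem 13.7.6]{KM}.

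The measure $\nu_v$ gives mass $1/r$ to each of the corresponding points $\eta_i$. The numbers $g_i=g_v(\eta_1,\eta_i)$ have sum zero and satisfy
$$\sum_{i'}(I_i\cdot I_{i'})(g_{i'}-g_i)=\Big(\frac1r-\delta_{1i}\Big)\frac{\log\ell}{\varphi(\ell^k)}.$$
If $g_i$ is the smallest of them, the left side is at least $-srg_i$. Since $\mu=\mu'\ell^{3k-2}(\ell^2-1)$, we obtain $g_i\ge-8\log\ell/\mu$.

Let $v$ be archimedean, so that $|j(x)|=|j(y)|=1$. We use the spectral gap (compare \cite{Br}). The difference between $g_v$ and the Green function of the hyperbolic probability measure is $(\phi(j(x))+\phi(j(y)))/\mu$, for a fixed continuous function $\phi$ on $\C$. The hyperbolic Green function is
$$2\pi\int_0^\infty\big(K_t(x,y)-1/V\big)\,dt,$$
where $K_t\ge0$ is the heat kernel and $V=\pi\mu/3$. Now $K_1(x,x)$ and $K_1(y,y)$ are at most the corresponding values for level one, so they are bounded. Selberg's eigenvalue bound \cite{Se} then gives $K_t(x,y)-1/V\ll e^{-3t/16}$ for $t\ge1$. Splitting the integral at $t=6\log\mu$ shows that it is at least $-O(\log N)/\mu$.

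The second claim follows from \eqref{pairing}.
\end{proof}

\begin{Lem}\label{self}
Let $S$ be the set of cusps and elliptic points of $X_0(N)$. For every non-special point $x$ of $X_0(N)$,
$$\|x\|^2\ge\Big(\frac16-\frac{|S|}\mu\Big)h(x)+\sum_{e\in S}\langle x,e\rangle-O(\log N).$$
\end{Lem}

\begin{proof}
For $a\in\{0,1728,\infty\}$ let $B_a$ be the open disc of radius $r_v$ about $a$, in the parameter $j-a$ or $1/j$. Here $r_v=10^{-4}$ for archimedean $v$, and $r_v=|6N|_v^c$ for finite $v$, with a large absolute constant $c$. The three discs are disjoint.

The set $j^{-1}(B_a)$ is a disjoint union of discs, one about each point $e$ above $a$. On each of them the map is $u\mapsto u^k$ in suitable coordinates with $|u|<1$, where $k$ is the ramification index at $e$. For archimedean $v$ this is covering theory. For finite $v$ and $a=\infty$ it follows from the Tate curve. For finite $v$ and $a=0,1728$, use the families $y^2=x^3+sx+1$ and $y^2=x^3+x+s$, for which $s^3$, respectively $s^2$, is a local coordinate on the $j$-line. Multiplication by $N$ has derivative $N$. So by Hensel's lemma all $N$-torsion points are analytic in $s$ on a disc of radius $|6N|_v^{O(1)}$, which gives the claim.

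Let $x'$ run over the $\mu-1$ other points with the same $j$-invariant $j$ as $x$. Suppose that $x$ lies in the disc about $e$, with coordinate $u$. Then $-k\log|u|_v\ge l_v(j,a)-c_v$. By Lemma \ref{mumford} and the minimum principle, $g_v+c_v/\mu$ is at least the Green function of the disc. Hence
$$g_v(x,e)\ge-\log|u|_v-c_v.$$
Likewise, the $k-1$ points $x'$ with coordinates $\zeta u$, $\zeta^k=1$, contribute at least $-(k-1)\log|u|_v-\log|k|_v-c_v$ to $\sum_{x'} g_v(x,x')$.

If $e\notin S$, then $k=3$ for $a=0$ and $k=2$ for $a=1728$. Bounding all other terms by Lemma \ref{mumford}, we get
$$\sum_{x'}g_v(x,x')+\sum_{e\in S}g_v(x,e)\ge\tfrac23l_v(j,0)+\tfrac12l_v(j,1728)+l_v(j,\infty)-c_v .$$
This also holds when $j$ lies in none of the $B_a$.

Now sum over $v$ with weights $n_v$. The right side gives at least $\frac{13}6h(x)-O(\log N)$. On the left use \eqref{pairing} and $\sum_{x'}\langle x,x'\rangle=-\|x\|^2$.
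\end{proof}

We need two more facts. First, an isogeny of degree $n$ changes the height of $j$ by at most $12\log n+10$ \cite{Paz}. Second, two isogenous elliptic curves over a field of degree $d$ are joined by an isogeny of degree at most $10^7d^2(\max(h_F,985)+4\log d)^2$, where $h_F\le h(j)/12+O(1)$ is the stable Faltings height of either curve \cite[Th\'eor\`eme 1.4]{GR}. Without CM, a cyclic isogeny has minimal degree. So for a non-special point $x$ of degree $\le d$ on $X_0(N)$, with $N$ large,
\begin{equation}\label{large}
h(x)\gg_d\sqrt N .
\end{equation}

\section{Hecke correspondences}\label{hecke}

From now on a {\it divisor} is a possibly infinite sum $A=\sum A(y)\,y$ of non-special points, with real or complex coefficients. Relative to a reference height $h\ge1$, its {\it mass} is
$$|A|=\sum_y|A(y)|\max(1,h(y)/h).$$
On a given curve $\|y\|^2\ll h(y)+1$. So a divisor of finite mass has a class in the completion of $J(\overline\Q)\otimes\C$.

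Put $G={\rm GL}_2(\A)$ and $n(g)=|\det g|_{\A}^{-1}$. Let $\cO_N$ be the ring of matrices $\sm a&b\\c&d\esm\in M_2(\widehat\Z)$ with $N\mid c$, and let $U\subseteq\cO_N^*$ be the subgroup with $a \bmod N\in\Delta$.

A non-cuspidal point of $X_\Delta(N)$ is an orbit $x=\tilde xU$. Here $\tilde x$ is an elliptic curve up to isogeny with a basis of its rational adelic Tate module, and $G$ acts on the basis from the right. If $x$ is non-special, the stabilizer of $\tilde x$ in $G$ is $\Q^*$.

For a $U$-bi-invariant Schwartz function $\Phi$ on $M_2(\A)$ and $t>0$, put
$$\Theta_\Phi(t)x=\sum_{g\in U\backslash G}\Phi(g)e^{-2\pi tn(g)}\,\tilde xg^{-1}U,\qquad
\Theta^\vee_\Phi(t)x=\sum_{g\in G/U}\Phi(g)e^{-2\pi tn(g)}\,\tilde xgU.$$
These induce elements of ${\rm End}(J)\otimes\C$. Let $\widehat\Phi(g)=\int\Phi(g')\psi({\rm tr}\,gg')\,dg'$, where $\psi$ is the standard character of $\A/\widehat\Z$ and $M_2(\widehat\Z)$ has volume $1$.

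\begin{Prop}\label{gj}
\begin{itemize}
\item[(a)] $\Theta_\Phi(t)+t^{-2}\Theta^\vee_{\widehat\Phi}(1/t)=0$ in ${\rm End}(J)\otimes\C$.
\item[(b)] Let $D$ be the Galois orbit of a non-special point, and let $t>0$. Then $\Psi_1-\Psi_2$ has class zero, where
$$\Psi_1=\sum_{x\in D}\sum_{g\in U\backslash G}\frac{\Phi(g)}{n(g)}e^{-2\pi tn(g)}\,\tilde xg^{-1}U,\quad
\Psi_2=\sum_{x\in D}\sum_{g\in G/U}\frac{\widehat\Phi(g)}{n(g)}e^{-2\pi n(g)/t}\,\tilde xgU.$$
\end{itemize}
\end{Prop}

\begin{proof}
The algebra ${\rm End}(J)\otimes\C$ acts faithfully on $H^1(X,\C)$. This is a sum of spaces $\pi^U$, where $\pi$ is the unitary representation of $G$ attached to a newform $f$ of weight $2$. Put
$$Z(s,\Phi)=(2\pi)^{-s}\Gamma(s)\int_G\Phi(g)n(g)^{-s}\pi(g)\,dg,$$
and define $Z^\vee$ in the same way with $\pi(g^{-1})$. These are the Mellin transforms of $\Theta_\Phi$ and $\Theta_\Phi^\vee$.

By Godement--Jacquet \cite[Theorems 3.3 and 13.8]{GJ}, $Z(s,\Phi)$ is the product of $(2\pi)^{-s}\Gamma(s)L(f,s)$ and a finite Dirichlet series, and
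$$Z(s,\Phi)=-Z^\vee(2-s,\widehat\Phi).$$
The sign is the archimedean root number in weight $2$. Mellin inversion gives (a).

The operator $\int_0^\infty\Theta_\Phi(u)\,du$ acts on $\pi^U$ by $Z(1,\Phi)$, so it vanishes there if $L(f,1)=0$. If $L(f,1)\ne0$, the abelian variety of $f$ has finitely many rational points by Kato's theorem \cite[Corollary 14.3]{Kat}. Hence the operator annihilates $J(\Q)\otimes\C$, which contains the class of $D$. Split the integral at $u=t$ and apply (a) to the part $u<t$. This gives (b).
\end{proof}

We now specialize to $X_0(N)$. A {\it morphism} $(E,\cC)\to(E',\cC')$ is an isogeny that maps $\cC$ into $\cC'$. The dual of a morphism is a morphism. Let $\cT_nx$ be the sum of the targets of the morphisms of degree $n$ out of $x$, counted up to isomorphism of the target. The $\cT_n$ are multiplicative in $n$, and for $(n,N)=1$ they are the usual Hecke correspondences. Sorting kernels by the order $r$ of their intersection with $\cC$ gives
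$$\deg\cT_n\le\sum_{r\mid n}\sigma(r)\sigma(n/r)\ll n^{1+\epsilon},$$
uniformly in $N$.

For non-special $x,y$ let $n(x,y)$ be the least degree of a morphism $x\to y$, or $\infty$ if there is none. Every morphism is a multiple of a least one. So $y$ occurs in $\cT_nx$ once if $n=k^2n(x,y)$ for an integer $k$, and not at all otherwise.

The characteristic function of $\cO_N$ has Fourier transform $N^{-1}$ times the characteristic function of $\sm 0&1\\N&0\esm^{-1}\cO_N$. By Proposition \ref{gj}(a), the {\it effective} divisor
$$Z_t(x)=\sum_ne^{-2\pi nt}\,\cT_nx+\frac1{Nt^2}\sum_ne^{-2\pi n/(Nt)}\,\cT_nW_Nx$$
has class zero. If $1/N\le t\le1$ and $h(x)\le2h$, then
\begin{equation}\label{massZ}
|Z_t(x)|\ll(t^{-2}+N)N^\epsilon .
\end{equation}
The coefficient of $y$ in $Z_t(x)$ is
\begin{equation}\label{coef}
\vartheta\big(t\,n(x,y)\big)+\frac1{Nt^2}\,\vartheta\Big(\frac{n(W_Nx,y)}{Nt}\Big),
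\end{equation}
where $\vartheta(u)=\sum_{k\ge1}e^{-2\pi uk^2}$ lies between $(8u)^{-1/2}-1$ and $(8u)^{-1/2}$.

\begin{Lem}\label{R}
Let $N$ be large, and let $x$ be a non-special point of $X_0(N)$ with $h(x)\le2h$. There is an effective divisor $R_x$ of class zero and mass $\ll N^{3/4+\epsilon}$ such that
\begin{itemize}
\item[(a)] $R_x(x)=1$, and $R_x(y)\le3/4$ for $y\ne x$;
\item[(b)] $R_x(y)\gg n(x,y)^{-1/2}$ if $n(x,y)\le\sqrt N$.
\end{itemize}
\end{Lem}

\begin{proof}
Take $t=100/\sqrt N$. In $\sqrt{8t}\,Z_t(x)$ the coefficient of $x$ lies between $1-o(1)$ and $1.01$. Every other coefficient is at most $2^{-1/2}+0.01<3/4$. Divide by the coefficient of $x$. Part (b) holds because $\vartheta(u)\gg u^{-1/2}$ for $u\le100$.
\end{proof}

\section{Divisors of small mass}\label{mass}

Write a real divisor as $A=A^+-A^-$, with $A^\pm$ effective and disjoint. If $h\ge\log N$, Lemma \ref{mumford} gives $\langle A^+,A^-\rangle\le O(h|A^+||A^-|/N)$. Therefore
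\begin{equation}\label{cut}
\|A^+\|^2\le\|A\|^2+O\big(h\,|A^+|\,|A^-|/N\big).
\end{equation}
This is the truncation argument familiar from Zariski's lemma. We use it twice.

\begin{Prop}\label{positive}
Fix $s$, let $N$ be large in terms of $s$, and let $h\ge N^{1/4}$. Let $W$ be an effective divisor on $X_0(N)$ supported on at most $s$ points, all with height in $[h/2,2h]$. Then
$$\|W\|^2\gg_s|W|^2h.$$
\end{Prop}

\begin{proof}
We use induction on $s$. Let first $W=x$, and let $e$ be an elliptic point. Since $R_x-x$ is effective and does not contain $e$, Lemma \ref{mumford} gives
$$\langle x,e\rangle=-\langle R_x-x,e\rangle\ge-O(hN^{-1/4+\epsilon}).$$
There are $O(N^\epsilon)$ elliptic points and $O(N^{1/2+\epsilon})$ cusps, and the cusps have class zero. So Lemma \ref{self} gives $\|x\|^2\ge h(x)/7$.

Now let $W$ have $s\ge2$ points. Scale it so that its largest coefficient is $W(x)=1$. Choose another point $y$ of $W$ and put $A=W-W(y)R_y$. Then $A$ has the same class as $W$, and $|A^-|\ll N^{3/4+\epsilon}$. By Lemma \ref{R}(a), $A^+$ is supported on the points of $W$ other than $y$, and $A^+(x)\ge1/4$. By \eqref{cut} and induction,
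$$\|W\|^2\ge\|A^+\|^2-o(h)\gg_sh .\qedhere$$
\end{proof}

Next comes the maximum principle. We consider a sequence of the following data, in which $P\to\infty$ while $c\ge1$ is fixed:
\begin{itemize}
\item a natural map $\pi:X=X_\Delta(N)\to X_0(P)$ with $\deg\pi\le c$ and $N\le cP$;
\item a reference height $h\ge P^{1/4}$;
\item a set $B$ of at most $c$ non-special points of $X_0(P)$, each of height $h+O(\log P)$;
\item an effective divisor $Z'$ on $X$ of class zero, with $|Z'|=o(P)$ and $\sup_yZ'(y)\to0$.
\end{itemize}

\begin{Prop}\label{max}
Let $\Psi$ be a divisor of class zero on $X$ such that for all $y$
\begin{equation}\label{hyp}
|\Psi(y)|\le Z'(y)+c\sum_{b\in B}\frac1{n(b,\pi y)}\exp\Big(-\frac{n(b,\pi y)}{cP^{3/5}}\Big).
\end{equation}
Then $\sup_y|\Psi(y)|\to0$.
\end{Prop}

\begin{proof}
We may assume that $\Psi$ is real, and it suffices to bound it from above. Note that $|\Psi|\ll|Z'|+P^{3/5+\epsilon}=o(P)$.

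Fix $\delta>0$, put $t=(2\pi cP^{3/5})^{-1}$, and let
$$Z=Z'+\pi^*\sum_{b\in B}\big(\delta R_b+cP^{-1/2}Z_t(b)\big).$$
This divisor is effective of class zero. By \eqref{massZ} and \eqref{coef}, $P^{-1/2}Z_t(b)$ has mass $\ll P^{7/10+\epsilon}$ and coefficients $\ll P^{-1/10}$. Hence
$$|Z|=o(P),\qquad \sup_yZ(y)\le c\delta+o(1).$$

Consider the term $ce^{-2\pi tn}/n$ of \eqref{hyp}, where $n=n(b,\pi y)$. If $n>\sqrt P$, it is at most the coefficient of $\pi y$ in $cP^{-1/2}Z_t(b)$. If $n_0\le n\le\sqrt P$, with $n_0$ depending only on $c$ and $\delta$, it is at most $\delta R_b(\pi y)$ by Lemma \ref{R}(b).

So $W=(\Psi-Z)^+$ is supported on the points $y$ with $n(b,\pi y)<n_0$ for some $b$. Their number is bounded along the sequence, and their heights are $h+O(\log P)$. Since $\Psi-Z$ has class zero and mass $o(P)$, Proposition \ref{positive} and \eqref{cut} give
$$|W|^2h\ll\|\pi_*W\|^2\le c\,\|W\|^2\le o(h)\,|W| .$$
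Thus $|W|\to0$, and $\sup_y\Psi(y)\le c\delta+o(1)$. Finally let $\delta\to0$.
\end{proof}

\section{Atkin--Lehner involutions}\label{AL}

\begin{Prop}\label{fricke}
There is a constant $C_0=C_0(d)\ge4d$ with the following property. Let $N>C_0$, and let $x$ be a non-special point of degree $\le d$ on $X_0(N)$, with Galois orbit $D$. Then
$$\sum_{x'}\frac1{n(W_Nx',x)}>\frac34,$$
where $x'$ runs over those points of $D$ for which $n(W_Nx',x)$ divides a power of $N$.
\end{Prop}

\begin{proof}
Let $N\to\infty$. Apply Proposition \ref{gj}(b) to the characteristic function of $\cO_N$, with $t=N^{-1/2}$. It shows that
$$\Psi=\sum_n\frac{e^{-2\pi n/\sqrt N}}n\,\cT_n(D-W_ND)$$
has class zero. By \eqref{large}, Proposition \ref{max} applies with $P=N$, $h=h(x)$, $B=D\cup W_ND$ and $Z'=0$.

Dropping the exponentials changes each coefficient of $\Psi$ by $O(N^{-1/4})$. So the coefficients of the formal sum $\sum_n n^{-1}\cT_n(D-W_ND)$ tend to zero uniformly. This remains true after applying
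$$\prod_q\big(1-q^{-1}\cT_q+q^{-1}\big),$$
where $q$ runs over the primes $q\le10d$ not dividing $N$. That operator removes from the sum exactly the $n$ divisible by one of these $q$.

Write $\sum^*$ for a sum over the remaining integers. The coefficient of $x$ is then
$$\Big({\sum_k}^*k^{-2}\Big)\Big({\sum_{x'\in D}}^*\frac1{n(x',x)}-{\sum_{x'\in D}}^*\frac1{n(W_Nx',x)}\Big).$$
The first two sums are at least $1$, so the last one is at least $1-o(1)$. A denominator in it that does not divide a power of $N$ exceeds $10d$. Such terms contribute at most $1/10$ in total.
\end{proof}

We use the trees attached to an isogeny class, as in \cite{El}. Let $E$ be an elliptic curve over $\overline\Q$ without CM. For a prime $\ell$, the curves isogenous to $E$, taken up to isogeny of degree prime to $\ell$, are the vertices of a tree $\fT_\ell$. A curve in the class is determined by its vertices in all the trees, and a cyclic subgroup of order $\ell^e$ gives a path of length $e$ in $\fT_\ell$.

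The group $\Gamma$ of all $\sigma\in G_\Q$ with $E^\sigma$ isogenous to $E$ acts on $\fT_\ell$ with finite orbits. So it fixes a point $o_\ell$, which is a vertex or the midpoint of an edge.

\begin{Cor}\label{shape}
Let $x=(E,\cC)$ be a non-special point of degree $\le d$ on $X_0(N)$, with $N>1$.
\begin{itemize}
\item[(a)] If all primes dividing $N$ exceed $C_0$, then $W_Nx$ is a conjugate of $x$.
\item[(b)] If $\ell^{2k}\mid N$ for a prime $\ell$, then $\ell^k\le C_0$. In particular, if $N$ is large, it has a prime factor $>C_0$.
\end{itemize}
\end{Cor}

\begin{proof}
Some denominator in Proposition \ref{fricke} is less than $2d$. In case (a) it must be $1$.

(b) A path of length $2k$ contains a path of length $k$ along which the distance to $o_\ell$ changes by $k$. So we obtain a point $y$ of degree $\le d$ on $X_0(\ell^k)$, whose endpoints $v,v'$ have distances to $o_\ell$ differing by $k$. Suppose $\ell^k>C_0$. Then there is a morphism $W_{\ell^k}y^\sigma\to y$ of degree $\ell^m<2d$. So $\sigma\in\Gamma$, and $\sigma v'$ is within distance $m$ of $v$. This forces $k\le m$, a contradiction.
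\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
By Corollary \ref{shape}(b), some prime $p>C_0$ divides $N$. We may replace $N$ by its radical. Each $\ell\mid N$ then gives an edge $e_\ell$ of $\fT_\ell$ at $E$. After applying Atkin--Lehner involutions, we may assume that each $e_\ell$ begins the path from $E$ to $o_\ell$. Then an element of $\Gamma$ that fixes $E$ in $\fT_\ell$ also fixes $e_\ell$.

We claim that for every $\ell\mid N$ some $\sigma_\ell\in\Gamma$ moves $E$ in $\fT_\ell$ and in no other tree.

For $\ell=p$ this is Corollary \ref{shape}(a) at level $p$, and $\sigma_p$ reverses $e_p$. Suppose that the claim fails for some $\ell\ne p$. Let $y$ be the image of our point on $X_0(\ell p)$. Then $y^{\sigma_p}=W_py$.

Let $y^\sigma$ be a conjugate for which $n(W_{\ell p}y^\sigma,y)$ is a power of $\ell$. Then $\sigma\in\Gamma$, and $\sigma_p^{-1}\sigma$ fixes $E$ in all trees other than $\fT_\ell$. By assumption it also fixes $E$ in $\fT_\ell$, and so it fixes $y$. Thus $y^\sigma=W_py$, and $n(W_{\ell p}y^\sigma,y)=n(W_\ell y,y)=\ell$.

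The sum in Proposition \ref{fricke} for $y$ is therefore at most $1/\ell+d/p\le3/4$. This contradiction proves the claim.

For a set $L$ of primes dividing $N$, the product of the $\sigma_\ell$ with $\ell\in L$ moves $E$ exactly in the trees $\fT_\ell$ with $\ell\in L$. So $j(E)$ has at least $2^{\omega(N)}$ conjugates.
\end{proof}

\section{Isogeny characters}\label{char}

In this section we prove Theorem \ref{main}(a). Suppose that there is a sequence of counterexamples $x_0=(E,\cC)$ of degree $\le d$ with $N\to\infty$. Put $K=\Q(x_0)$. For each of them there is an even character $\chi$ modulo $N$, of prime order $s$, such that $\chi\circ\lambda$ is trivial on $G_K$.

\subsection{Reductions}
By Theorem \ref{main}(b) and Corollary \ref{shape}(b), we may pass to a subsequence along which $N=MP'$. Here $M$ is fixed, $P'>1$ is square-free, and the least prime factor of $P'$ tends to infinity.

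For $p\mid P'$, Corollary \ref{shape}(a) shows that an element of $\Gamma$ reverses the edge given by $\cC[p]$. So $o_p$ is the midpoint of that edge, and $\cC[P']$ is defined over $F=\Q(j(E))$. In particular, $K$ is already the field of the image of $x_0$ on $X_0(M)$.

\begin{Lem}
We have $s\le\max(d,M)$.
\end{Lem}

\begin{proof}
Otherwise $\chi$ is a character modulo $P'$, and $\chi\circ\lambda$ is defined on $G_F$. It is trivial there, because $[K:F]<s$. Let $y$ be the image of $x_0$ on $X_0(P')$. The point $W_{P'}y$ has the same field $F$ as $y$, and it is conjugate to $y$ by Corollary \ref{shape}(a). So $\chi$ also kills its isogeny character.

By the Weil pairing, the product of the two isogeny characters is the cyclotomic character, up to sign. Hence $F$ contains the cyclic field of degree $s>d$ that belongs to $\chi$. This is impossible.
\end{proof}

There are two cases, and we may assume that the same one occurs throughout the sequence.
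\begin{itemize}
\item[(I)] The conductor of $\chi$ does not divide $M$. Let $P$ be its greatest common divisor with $P'$, and regard $\chi$ as a Dirichlet character modulo $MP$.
\item[(II)] The conductor of $\chi$ divides $M$. Let $P=P'$, and regard $\chi$ as a Dirichlet character modulo $M$. We may assume that it is fixed.
\end{itemize}

Put $X=X_\Delta(MP)$ with $\Delta=\ker\chi$. The map $\pi:X\to X_0(P)$ has bounded degree. A point $x\in X$ above the image of $x_0$ on $X_0(MP)$ has field $K$. Therefore its Galois orbit $D$ maps injectively to $X_0(MP)$.

\subsection{A divisor of class zero}
Fix $z\ge M$, large in terms of $d$. For $g=\sm a&*\\ *&*\esm$ put
$$\Phi(g)=\begin{cases}\chi(a)&\text{if $g\in\cO_{MP}$ and $\det g$ is a unit at all primes $\le z$,}\\0&\text{otherwise.}\end{cases}$$
This is a $U$-bi-invariant product of local functions. Let $\Psi_1$ and $\Psi_2$ be the divisors of Proposition \ref{gj}(b) for $t=P^{-3/5}$.

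In each of them, the cosets $g$ that lead from a given $x'\in D$ to a given point $y$ are the positive rational multiples of a single coset. In particular they have distinct values of $n(g)$.

\begin{Lem}\label{psi}
Far enough along the sequence, $|\Psi_1(x)|\ge1/2$. Moreover
$$\sup_y|\Psi_1(y)-\Psi_2(y)|\to0.$$
In case {\rm(I)} we also have $\sup_y|\Psi_2(y)|\to0$.
\end{Lem}

\begin{proof}
A term of $\Psi_1(x)$ with $n(g)=1$ has $g\in\cO_{MP}^*$. Since $D$ injects into $X_0(MP)$, it comes from $x'=x$ and $g\in U$. This term tends to $1$. All other terms have $n(g)>z$, and together they are $O(dz^{-1/2})$. This proves the first claim.

For the rest we verify \eqref{hyp} for $\Psi_1-\Psi_2$, with $h=h(x)$ and $B=\pi D\cup W_P\pi D$. The condition on $h$ holds by \eqref{large}. A term of $\Psi_1(y)$ gives a morphism $\pi x'\to\pi y$ of degree $n(g)$. So $\Psi_1$ satisfies \eqref{hyp} with $Z'=0$.

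Put $m=M\prod_{q\le z}q$. At the primes $q\le z$, the factor $\widehat\Phi_q$ is bounded by $1$ and supported on $m^{-1}M_2(\Z_q)$. At the other primes $q\nmid P$ it is the characteristic function of $M_2(\Z_q)$.

In case (II), $|\widehat\Phi|\le1/P$, and $\widehat\Phi$ is supported on the elements $g=m^{-1}wg'$ with $g'\in\cO_P$. Here $w$ equals $\sm0&1\\P&0\esm^{-1}$ at the primes dividing $P$, and $1$ elsewhere. A term of $\Psi_2(y)$ thus gives a morphism of degree $n'=n(g')$ between $\pi y$ and $W_P\pi x'$. The absolute value of the term is at most
$$\frac{m^2}{n'}\exp\Big(-\frac{2\pi n'}{m^2P^{2/5}}\Big).$$
So \eqref{hyp} holds with $Z'=0$.

In case (I), for $p\mid P$ the factor $\widehat\Phi_p$ is $p^{-2}$ times a Gauss sum of a non-trivial character modulo $p$. It is supported on $\sm p^{-1}&0\\0&1\esm M_2(\Z_p)$. So $|\widehat\Phi|\le P^{-3/2}$, and $\widehat\Phi$ is supported on the elements $g=m^{-1}\sm P^{-1}&0\\0&1\esm g'$ with $g'\in M_2(\widehat\Z)$. The curve underlying $\tilde x'gU$ is then joined to that of $W_P\pi x'$ by an isogeny of degree $n(g')$. Hence $|\Psi_2(y)|\le Z'(y)$ for
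$$Z'=\frac{m^2}{\sqrt P}\sum_{x'\in D}\sum_{n'\ge1}\frac1{n'}\exp\Big(-\frac{2\pi n'}{m^2P^{2/5}}\Big)\,j^*\big(T_{n'}\,j(W_P\pi x')\big),$$
where $T_{n'}$ is the Hecke correspondence on the $j$-line. The divisor $Z'$ is a sum of fibres of $j$, so it has class zero. Its coefficients are $\ll P^{-1/2}$, which gives the last claim. Its mass is $\ll P^{9/10+\epsilon}$.

In both cases the second claim now follows from Proposition \ref{max}.
\end{proof}

In case (I) the three claims of Lemma \ref{psi} contradict each other.

\subsection{Characters of bounded conductor}
It remains to exclude case (II). We do so by evaluating $\Psi_1$ and $\Psi_2$ at a second point.

For $x'\in D$ let $r(x')$ be the prime-to-$P$ part of the degree of the cyclic isogeny between the curves underlying $x'$ and $x$, or $\infty$ if there is none. Number the points of $D$, and pass to a subsequence along which each $r(x')$ is either constant and finite, or tends to infinity.

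Fix a prime $q>z$ with $\chi(q)\ne1$ that divides none of the constant values. Let $g_0\in G$ be $\sm1&0\\0&q\esm$ at $q$ and $1$ elsewhere, and put $y=\tilde xg_0^{-1}U$.

\begin{Lem}\label{second}
$\Psi_1(y)=q^{-1}\Psi_1(x)+o(1)$ and $\Psi_2(y)=\overline\chi(q)q^{-1}\Psi_2(x)+o(1)$.
\end{Lem}

\begin{proof}
By the bounds in the previous proof, a point $x'$ contributes $O(1/r(x'))$ to each of the four coefficients, and dropping the exponentials changes them by $o(1)$. So we need only consider those $x'$ with $r(x')$ constant.

Since $q\nmid r(x')$, we can write $\tilde x=\tilde x'g_1^{-1}$, where the $q$-component of $g_1$ lies in ${\rm GL}_2(\Z_q)$. Below, $u$ runs over the positive rational numbers.

The terms of $\Psi_1(x)$ come from $g=ug_1$, and those of $\Psi_1(y)$ from $g=ug_0g_1$. These two elements have the same value of $\Phi$, and the second has $q$ times the value of $n$.

The terms of $\Psi_2(x)$ come from $g=ug_1^{-1}$, and those of $\Psi_2(y)$ from $g=uq\,g_1^{-1}g_0^{-1}$. Again the second has $q$ times the value of $n$. At the place $q$, both are integral exactly when $u\in\Z_q$. Away from $q$ they differ by the scalar $q$. This scalar multiplies $\Phi$ by $\chi(q)$, and hence $\widehat\Phi$ by $\overline\chi(q)$.
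\end{proof}

By Lemma \ref{psi}, $\Psi_1-\Psi_2$ tends to zero at both $x$ and $y$. With Lemma \ref{second} we get $(1-\overline\chi(q))\Psi_1(x)\to0$. This contradicts $|\Psi_1(x)|\ge1/2$, and Theorem \ref{main} is proved.

\section{Quadratic points}\label{quadratic}

We now deduce Theorem \ref{quad}. Let $N$ be large, and let $x$ be a non-special point of degree $\le2$ on $X_\Delta(N)$.

By \eqref{bound} we have $i(\Delta)=1$ and $\omega(N)=1$. By Corollary \ref{shape}(b), $N$ is prime. By Corollary \ref{shape}(a), $W_Nx$ is a conjugate of $x$. It differs from $x$, because fixed points of $W_N$ are special. So $\{x,W_Nx\}$ is the Galois orbit of $x$, and the image of $x$ on $X_0^*(N)$ is rational. This proves part (b).

It also shows that only finitely many intermediate curves have a non-special point of degree $\le2$. Applying Proposition \ref{jks} to each of them gives part (a). For part (c) only the CM points are left.

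\begin{Lem}
Let $p$ be a large prime and $\Delta\ne\F_p^*$. The CM points of degree $\le2$ on $X_\Delta(p)$ are those listed in Theorem \ref{quad}(c).
\end{Lem}

\begin{proof}
Let $(E,\cC)$ be the image of such a point on $X_0(p)$. The order $\mathfrak o={\rm End}(E)$ has class number $\le2$, so it lies in a finite set, and $p$ is prime to its discriminant. Let $H$ be the ring class field of $\mathfrak o$. By the theory of complex multiplication, the action on $E[p]$ maps $G_H$ onto $(\mathfrak o/p)^*/\mathfrak o^*$.

If $\cC$ were not an $\mathfrak o$-module, the point $(E,\cC)$ would have at least $(p-1)/3$ conjugates. So $p=\mathfrak p\overline{\mathfrak p}$ splits and $\cC=E[\mathfrak p]$. The field of $(E,\cC)$ is then $H$, and therefore $\mathfrak o$ has class number one.

The fibre of $X_\Delta(p)$ over $(E,\cC)$ is $\F_p^*/\Delta\mathfrak o^*$, and $G_H$ acts transitively on it. So its points are quadratic if and only if $\Delta\mathfrak o^*=\F_p^*$. Since $-1\in\Delta\ne\F_p^*$, there are exactly two possibilities:
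\begin{itemize}
\item $\mathfrak o=\Z[\sqrt{-1}]$, $i(\Delta)=2$, and $\sqrt{-1}$ is not a square in $\F_p$. This means $p\equiv5\bmod8$.
\item $\mathfrak o=\Z[\zeta_3]$, $i(\Delta)=3$, and $\zeta_3$ is not a cube in $\F_p$. This means $p\equiv4,7\bmod9$.
\end{itemize}
In either case $\mathfrak p$ and $\overline{\mathfrak p}$ give one point each.
\end{proof}

This completes the proof of Theorem \ref{quad}.

\end{document}
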